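\documentclass[12pt]{article}
\title{The Shelah conjecture for strong $n$-dependent fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\ch}{\operatorname{char}}

\begin{document}
\maketitle

\begin{abstract}
We extend the Shelah and henselianity conjectures from dp-finite fields to all fields that are strong, in the sense of Adler, and $n$-dependent for some $n$. Neither NIP nor a finite bound on the burden is assumed. Such a field has at most one definable V-topology, and its reduct to the language of rings is dp-finite. In particular, the Chernikov--Hempel conjecture holds for strong fields.
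\end{abstract}

\section{Introduction}

Finite dp-rank combines two restrictions: a finite bound on the depth of inp-patterns, and NIP. Johnson \cite{VI} proved the Shelah and henselianity conjectures under this hypothesis. We weaken both restrictions at once. A theory is \emph{strong} if it has no inp-pattern of infinite depth \cite{Adler}. It is \emph{$n$-dependent} if no formula $\phi(x;y_1,\ldots,y_n)$ cuts out all subsets of arbitrarily large grids $A_1\times\cdots\times A_n$ as $x$ varies. The case $n=1$ is NIP, and the condition gets weaker as $n$ grows. In the next two theorems, extra structure is allowed.

\begin{theorem}[henselianity]\label{hens}
If a valued field is strong and $n$-dependent for some $n$, then it is henselian.
\end{theorem}

\begin{theorem}[Shelah conjecture]\label{shelah}
Suppose that a field $K$ is strong and $n$-dependent for some $n$. If $K$ is not finite, real closed or algebraically closed, then some non-trivial henselian valuation on $K$ is definable in the language of rings.
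\end{theorem}

Chernikov and Hempel \cite{CH} conjectured that $n$-dependent pure fields are NIP. We obtain this for strong fields, together with a classification.

\begin{theorem}\label{class}
A pure field is strong and $n$-dependent for some $n$ if and only if it is dp-finite. Such fields are therefore the ones listed in \cite[Theorem~1.3]{VI}.
\end{theorem}

\begin{remark}
Neither hypothesis of Theorem~\ref{shelah} can be omitted. Pseudofinite fields are strong and violate the conclusion. So does the stable field constructed in \cite{new}; its stability rests on the recently announced proof of the geometric Lang conjecture. We do not classify the strong fields that fail to be $n$-dependent for every $n$; see \S\ref{questions}.
\end{remark}

\subsection{Reduction to the power maps}

As in \cite{VI}, henselianity comes from a uniqueness statement.

\begin{theorem}\label{vtop}
An infinite field, possibly with extra structure, that is strong and $n$-dependent for some $n$ has at most one definable V-topology.
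\end{theorem}

Johnson builds a field topology from difference sets, proves that it has finite weight, and combines the openness of the squaring map with a decomposition theorem. We keep the difference sets and the open power maps. His arguments for them use dp-rank and NIP, so we replace these arguments. In \S\ref{top} we construct a topology $\tau$, and in \S\ref{thick} we limit the ways in which definable sets can divide locally. In \S\ref{power} we prove that the $\ell$th power map is $\tau$-open for $\ell\ne\ch K$. In \S\ref{val} we pass from $\tau$ to a valuation.

The closest later result in the literature is the theorem of Johnson and Ye \cite{JY} that infinite strongly stable fields are algebraically closed. Lemma~\ref{nest} below adapts their key lemma, which goes back to Krupi\'nski and Pillay \cite{KP}. They too apply it to power classes. The ideas in \S\ref{thick} and Lemma~\ref{recur} are related to the work on generic sets in NTP$_2$ groups in \cite{MOS}. The passage from weak mixing to independence in Lemma~\ref{color} is familiar in dynamics \cite{HLY}. For $n$-dependent fields, Hempel \cite{Hempel} proved Artin--Schreier closedness, and Chernikov and Hempel \cite{CH} proved henselianity in positive characteristic.

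\subsection{Conventions}

Until \S\ref{proofs}, $K$ is a monster model of an infinite field, possibly with extra structure, which is strong and $n$-dependent. ``Definable'' allows parameters. Fix a countable subfield $k$ of infinite transcendence degree. All models are small and contain $k$. We write $\Sigma_sX$ for the $s$-fold sum $X+\cdots+X$. A set $X$ \emph{absorbs} $S$ if $\epsilon S\subseteq X$ for some $\epsilon\ne0$.

A \emph{row} is a sequence $(X_j)_{j<\omega}$ of subsets of $K$, defined by instances of one formula $\phi$, any $q$ of which have empty intersection. The pair $(\phi,q)$ is its \emph{form}. Thus a definable set divides over $A$ when it belongs to a row of $A$-conjugates. A \emph{pattern of depth $r$} consists of rows $(X_{i,j})_j$ for $1\le i\le r$, and a point $z_e$ in each \emph{cell} $C_e=\bigcap_iX_{i,e_i}$, for $e\in\omega^r$. When $r=0$ the only cell is $K$.

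Strongness says that there is no infinite list of forms all of whose initial segments come from patterns. By compactness, this can be tested on arbitrarily long finite rows. In particular, patterns whose rows share one form have bounded depth; this is NTP$_2$.

A \emph{box} is a family of tuples indexed by some $\omega^r$. It is \emph{indiscernible} over $A$ if all its sub-boxes, indexed by products of infinite subsets of $\omega$, have the same type over $A$. By Ramsey's theorem, from any box we can \emph{extract} an $A$-indiscernible box, which inherits every $A$-formula true of all finite sub-boxes of a given size. Likewise we can extract from several boxes a \emph{mutually indiscernible} family, meaning that each finite product is indiscernible. When extracting from a pattern, we carry along the parameters of the rows.

\begin{fact}\label{box}
Let $(X_e)$ be instances of one formula whose parameters form an indiscernible box over a model $M$. If $\bigcap_eX_e=\emptyset$, then $X_e$ divides over $M$.
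\end{fact}

Indeed, over models of an NTP$_2$ theory, forking equals dividing \cite{CK}, and a finite intersection along an indiscernible sequence of non-forking sets does not fork \cite{BYC}. Apply this to one coordinate at a time.

Fields interpretable in $K$, with their induced structure, are again $n$-dependent. They are strong because strongness passes from one variable to finitely many \cite{Chernikov}.

\section{Thick sets and rich sets}

\subsection{The use of $n$-dependence}

Given disjoint definable sets $X_0,X_1$, elements $b_1,\ldots,b_s$, and a function $\pi$ from the subsets of $\{1,\ldots,s\}$ to $\{0,1\}$, put
\[ X_\pi=\bigcap_{S}\Big(X_{\pi(S)}-\sum_{i\in S}b_i\Big). \]
When $b_{s+1}$ is added, the new sets have the shape $X_{\pi'}\cap(X_{\pi''}-b_{s+1})$.

\begin{remark}\label{cube}
For large $s$, some $X_\pi$ is empty. Otherwise, split the $b_i$ into $n$ long blocks. The formula $x+y_1+\cdots+y_n\in X_0$ then cuts out every subset of the product of the blocks.
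\end{remark}

\begin{fact}[{\cite{KR}; see also \cite[Chapter~9]{Auslander}}]\label{mixing}
A minimal action of a countable abelian group on a compact metric space either has a continuous eigenfunction with non-trivial eigenvalue, or is weakly mixing. In the second case, every finite power of the action is topologically transitive.
\end{fact}

\begin{lemma}\label{color}
Let $V\subseteq K$ be a countable $k$-subspace, and partition $K$ into finitely many definable sets. Then some part $P$ is \emph{thick} in $V$: for each finite $S\subseteq V$ there is $v\in V$ with $v+S\subseteq P$.
\end{lemma}
\begin{proof}
The partition colors $V$. Let $\Omega$ be a minimal subflow of the orbit closure of this coloring under translation. By saturation, each element of $\Omega$ has the form $v\mapsto(\text{color of }x+v)$ for some $x\in K$. If $\Omega$ is a point, then it is a constant coloring, and we are done. So assume that two colors $X_0,X_1$ occur in $\Omega$.

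Suppose $\Omega$ is weakly mixing. For $b_i\in V$, each $X_\pi$ determines a clopen subset of $\Omega$. If these are all non-empty at stage $s$, then transitivity of a finite power gives $b_{s+1}\in V$ keeping them all non-empty. This contradicts Remark~\ref{cube}.

So there are a character $\xi\ne1$ of $V$ and a continuous $f:\Omega\to S^1$ with $f(\gamma+v)=\xi(v)f(\gamma)$. We may assume that $f$ takes the value $1$. Some clopen set separates $\{\operatorname{Re}f\ge\frac12\}$ from $\{\operatorname{Re}f\le0\}$. This yields a definable $X\subseteq K$ that contains each $v\in V$ with $\operatorname{Re}\xi(v)\ge\frac12$, and none with $\operatorname{Re}\xi(v)\le0$.

Fix $v_0$ with $\xi(v_0)\neq1$. The closure $\Gamma$ of $\xi(kv_0)$ is $S^1$ in characteristic $0$, and $\mu_p$ in characteristic $p$. Take a finite grid $E$ of points $(y_1,\ldots,y_n)\in k^n$ whose products $y_1\cdots y_n$ are linearly independent over the prime field. No non-trivial character of $\Gamma^E$ kills the image of the homomorphism
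\[ k\to\Gamma^E,\qquad x\mapsto\big(\xi(xy_1\cdots y_nv_0)\big)_{E}, \]
so this image is dense. Hence $xy_1\cdots y_nv_0\in X$ cuts out every subset of $E$, contradicting $n$-dependence.
\end{proof}

\begin{corollary}\label{synd}
Let $V$ be a countable $k$-subspace of $K$.
\begin{enumerate}
\item If finitely many translates of a definable set $X$ cover $V$, then $V\subseteq X-X$.
\item Let $Z_1,\ldots,Z_s$ be definable, with $V\subseteq F_i+Z_i$ for finite sets $F_i\subseteq V$. Then $\bigcap_iZ_i\ne\emptyset$.
\end{enumerate}
\end{corollary}
\begin{proof}
In (1), one of the translates is thick in $V$. In (2), a thick atom of the Boolean algebra generated by the $Z_i$ contains a $V$-translate of each $-F_i$. It therefore meets each $Z_i$, and so lies in each $Z_i$.
\end{proof}

\subsection{Rich sets}

\begin{definition}
A set $Y\subseteq K$ is \emph{rich} if every $\emptyset$-indiscernible box of elements of $K$ has an $\operatorname{Aut}(K)$-conjugate that is sent into $Y$ by some map $x\mapsto ax+b$ with $a\ne0$.
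\end{definition}

There are few types of boxes, so small rich sets exist. Supersets and affine images of rich sets are rich. A set that absorbs all small sets is rich.

\begin{lemma}\label{nest}
If $Y$ is definable and rich, and $Z$ is definable and infinite, then no definable map $Z\times Y\to K$ is finite-to-one.
\end{lemma}
\begin{proof}
Suppose $f$ is such a map, with fibers of size at most $q$. Let $(f_c)$ be a definable family of partial maps $K^2\to K$, with fibers of size at most $q$, that includes all conjugates of $f$ and their affine reparametrizations in the second variable. Define
\begin{align*}
\theta_1(z;a,c_1)&:\quad \exists y\ f_{c_1}(a,y)=z,\\
\theta_{i+1}(z;a,c_1,\ldots,c_{i+1})&:\quad \exists a',y\ \big(f_{c_1}(a',y)=z\wedge\theta_i(y;a,c_2,\ldots,c_{i+1})\big).
\end{align*}
With $z$ and the $c$'s fixed, at most $q^i$ elements $a$ satisfy $\theta_i$. So fixing the $c$'s and letting $a$ run through distinct values gives a row of form $(\theta_i,q^i+1)$.

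Suppose we have a pattern of depth $r$ made of such rows, for $\theta_1,\ldots,\theta_r$. We may take it to be indiscernible. By richness there are $c$ and distinct $a_j$, for $j<\omega$, such that all $f_c(a_j,z_e)$ are defined. These are the points of a pattern of the same kind for $\theta_1,\ldots,\theta_{r+1}$. By induction we contradict strongness.
\end{proof}

Let $\Ff$ consist of the definable sets that contain a finite intersection of sets $Y-Y$, with $Y$ definable and rich. This is a filter of definable sets, invariant under dilations and automorphisms. We will only use symmetric members of $\Ff$.

If $Z$ is infinite and definable, Lemma~\ref{nest} applied to $z-y$ gives an infinite definable $Z'\subseteq Z$ with $Z'-Z'\subseteq Y-Y$. Repeating this shows that each member of $\Ff$ is infinite. Intersecting dilates shows that each member absorbs finite sets. By saturation,
\begin{equation}\label{absorb}
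\text{any intersection of a small family of members of $\Ff$ absorbs every small set.}
\end{equation}

\section{The topology}\label{top}

\subsection{A group topology}

\begin{lemma}\label{halve}
There is $\nu$ such that for all $N\in\Ff$ and all $m$, some $N'\in\Ff$ satisfies $\Sigma_mN'\subseteq\Sigma_\nu N$.
\end{lemma}
\begin{proof}
Call $(s,N,m)$ \emph{bad} if no set $\Sigma_mN'$ with $N'\in\Ff$ is covered by finitely many translates of $\Sigma_{2s}N$. This is unaffected by dilating $N$. Suppose each $s$ occurs in a bad triple. Choose bad triples $(s_i,N_i,m_i)$ with $s_1=1$ and $s_{i+1}=s_i+m_i$.

Given $r$, we choose $c_i\ne0$ and $(b_{i,j})_{j<\omega}$ for $i=r,r-1,\ldots,1$ in turn. By (\ref{absorb}), choose $c_i$ so that $c_iN_i$ contains all sums $\sum_{h>i}b_{h,e_h}$. By badness, choose the $b_{i,j}$ in $\Sigma_{m_i}\bigcap_{h>i}c_hN_h$ so that the sets
\[ X_{i,j}=b_{i,j}+c_i\Sigma_{s_i}N_i\qquad(j<\omega) \]
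are pairwise disjoint. Since $s_i=1+\sum_{h<i}m_h$, the point $\sum_hb_{h,e_h}$ lies in $X_{i,e_i}$ for all $i$. The form of the $i$th row does not depend on $r$, so this contradicts strongness.

Thus some $s$ occurs in no bad triple. Given $N$ and $m$, take $N'$ with $\Sigma_mN'$ covered by finitely many translates of $\Sigma_{2s}N$. Let $J=\bigcap_{c\in k^\times}cN'$. If $x\in\Sigma_mJ$, then $kx\subseteq\Sigma_mN'$, so $x\in\Sigma_{4s}N$ by Corollary~\ref{synd}(1). By compactness, $J$ can be replaced by a finite intersection of dilates of $N'$. So $\nu=4s$ works.
\end{proof}

The sets $\Sigma_\nu N$, for $N\in\Ff$, therefore form a neighborhood basis at $0$ for a group topology $\tau$ on $(K,+)$. It is invariant under dilations and automorphisms, and is not discrete. The closure of $0$ is an ideal, so $\tau$ is Hausdorff or indiscrete. From now on, a \emph{neighborhood} is a symmetric definable $\tau$-neighborhood of $0$. Neighborhoods belong to $\Ff$.

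\subsection{Frames}

Call a pattern \emph{open} if there is a neighborhood $N$, its \emph{margin}, with $z_e+N+N\subseteq C_e$ for all $e$. We let each formula include an affine change of the variable, with the coefficients as parameters. By strongness, we can fix a list of forms that comes from an open pattern and is not a proper initial segment of another such list.

A \emph{frame} is an open pattern with this list of forms. We denote it by its points $(z_e)$. Affine images of frames are frames. Extraction over a set defining the margin turns a frame into a frame with the same margin.

\begin{lemma}\label{frame}
Let $(z_e)$ be a frame with margin $N$. There cannot exist a row $(X_j)$, a neighborhood $N'$, and points $p_{j,e}\in z_e+N$ with $p_{j,e}+N'\subseteq X_j$ for all $j,e$.
\end{lemma}
\begin{proof}
Adding the row $(X_j)$ would give a longer open pattern, with points $p_{j,e}$.
\end{proof}

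\begin{proposition}\label{ring}
The topology $\tau$ is a ring topology, and the dilates of a single neighborhood $B$ form a basis at $0$.
\end{proposition}
\begin{proof}
Fix a frame $(z_e)$ with margin $N$. Let $J=\{y:ky\subseteq N\}$, which is non-zero by (\ref{absorb}). Let $N_1$ be any neighborhood.

Suppose $x\neq0$ and $xz_e\in N_1$ for all $e$. Then finitely many translates of $\Sigma_4N_1$ cover $xN$. Otherwise there would be $b_j\in N$ with the sets $b_j+x^{-1}\Sigma_2N_1$ pairwise disjoint, and the points $z_e+b_j$ would contradict Lemma~\ref{frame}.

By compactness, finitely many of the conditions $xz_e\in N_1$ already imply that such a covering exists. They define a neighborhood $B'$. Corollary~\ref{synd}(1) gives
\[ B'J\subseteq\Sigma_8N_1. \]
Taking $\Sigma_8N_1\subseteq N$ and using $kJ=J$, we get $B'J\subseteq J$. So $J$ contains a neighborhood $B$. Letting $N_1$ vary, we see that every neighborhood contains $B'B$ for some neighborhood $B'$. Both assertions follow.
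\end{proof}

By saturation, any intersection of a small family of neighborhoods now contains a neighborhood. From here on, every model $M$ is assumed to define $B$, and to contain a frame inside $B$ together with the parameters of its rows and margin. Put
\[ R_M=\bigcup_{c\in M^\times}cB,\qquad I_M=\bigcap_{c\in M^\times}cB,\qquad G_M=(1+I_M)\setminus\{0\}. \]
Then $R_M$ is a ring containing $M$, and $I_M$ is an ideal of $R_M$. The ideal $I_M$ contains a neighborhood and lies in every $M$-definable neighborhood. If $\tau$ is indiscrete, then $R_M=I_M=K$ and $G_M=K^\times$.

\begin{lemma}\label{field}
$G_M$ is a subgroup of $R_M^\times$. Consequently, inversion is continuous.
\end{lemma}
\begin{proof}
Let $u=1+\epsilon\in G_M$, and let $(z_e)$ be a frame in $M\cap B$. Take distinct $m_j\in M\cap B$, and put $X_j=m_j+u\Sigma_3B$. The point $p_{j,e}=m_j+u(z_e-m_j)$ lies in $z_e+I_M$, and $p_{j,e}+uB\subseteq X_j$. By Lemma~\ref{frame}, two of the $X_j$ meet. So $u\Sigma_6B$ contains a non-zero element of $M$, whence $u^{-1}\in R_M$. Then $u^{-1}=1-\epsilon u^{-1}\in G_M$. Continuity follows by compactness.
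\end{proof}

\section{Thickening}\label{thick}

We now replace the neighborhood $N'$ in Lemma~\ref{frame} by a small set. Fix $M$ and write $I=I_M$. Let $E_0,E_1,\ldots$ be small rich subsets of $I$ containing $0$. Let $D_i=E_i+E_{i+1}+\cdots$ be the set of finite sums with at most one term from each $E_h$, $h\ge i$. Thus $D_i=E_i+D_{i+1}$. For sets $X$ and $F$, write
\[ X^F=\{x:x+F\subseteq X\}. \]

\begin{lemma}\label{step}
Let $A$ be a model containing $M$ and all the $E_i$. Suppose a definable set $X$ divides over $A$. Then there are $i$, a finite $F\subseteq D_{i+1}$, an element $\eta\in I$, and a definable $Y\supseteq E_i$ such that $X^F-\eta-Y$ divides over $A$.
\end{lemma}
\begin{proof}
Let $(X_j)$ be a row of $A$-conjugates of $X$, of form $(\phi(x;y),q)$. Consider patterns all of whose rows have form $(\phi(x+t;y),q)$, where $t$ is a parameter. Let $r_i$ be the largest depth of such a pattern whose points satisfy $z_e\in I$ and $z_e+D_i\subseteq C_e$. The $r_i$ are non-decreasing and, by NTP$_2$, bounded. Fix $i$ with $r_i=r_{i+1}$, and a pattern witnessing $r_i$. By extraction, we may assume that this pattern and the row $(X_j)$ are mutually indiscernible over $A$.

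No $t$ lies in all the sets
\[ X_j^{D_{i+1}}-\big(C_e^{D_{i+1}}\cap I\big). \]
For if it did, adding the row $(X_j-t)$ would show that $r_{i+1}>r_i$. By compactness, there are a finite $F\subseteq D_{i+1}$ and an $M$-definable neighborhood $N$ such that the sets $X_j^F-(C_e^F\cap N)$ have empty intersection. By Fact~\ref{box}, each divides over $A$.

Fix $j$ and $e$. After an automorphism over $A$ we have $X_j=X$. Put $\eta=z_e$ and $Y=(C_e^F\cap N)-\eta$. This set contains $E_i$, since $E_i+F\subseteq D_i$ and $\eta+E_i\subseteq I$.
\end{proof}

\begin{proposition}\label{key}
Let $(z_e)$ be a frame with an $M$-definable margin. There cannot exist a row $(X_j)$ and points $p_{j,e}\in z_e+I$ with $p_{j,e}+D_0\subseteq X_j$ for all $j,e$.
\end{proposition}
\begin{proof}
Suppose they exist. Take a model $A$ containing $M$, the $E_i$ and the $z_e$. Extraction gives a set $X$ dividing over $A$, and points $p_e\in z_e+I$ with $p_e+D_0\subseteq X$.

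We first reduce to the case where all the $E_i$ equal one additive group. Apply Lemma~\ref{step}. The definable set $Y_e=Y\cap(X^F-p_e)$ contains $E_i$, so it is rich, and
\[ X^F-\eta-Y\supseteq(p_e-\eta)+(Y_e-Y_e). \]
Taking conjugates over $A$, we get a row whose $j$th member contains, for each $e$, a translate of a member of $\Ff$ by a point of $z_e+I$. By (\ref{absorb}), some small rich additive group $V$ lies in $I$ and in all these members of $\Ff$. So we may start again with $E_i=D_i=V$ for all $i$.

Now if $P+V\subseteq X$, then $P+V\subseteq X^F$ for any $F\subseteq V$, and so
\[ (P-\eta-Y)+V\subseteq X^F-\eta-Y. \]
Apply Lemma~\ref{step} $2\nu$ times. We obtain a set $X'$ dividing over $A$, points $p'_e\in z_e+I$, and definable sets $Y_1,\ldots,Y_{2\nu}\supseteq V$ with
\[ p'_e-Y_1-\cdots-Y_{2\nu}\subseteq X'. \]
The set $Y=\bigcap_s(Y_s\cap-Y_s)$ contains $V$, so it is rich. Hence $\Sigma_\nu(Y-Y)$ is a neighborhood, and $p'_e+\Sigma_\nu(Y-Y)\subseteq X'$. Take a row of $A$-conjugates of $X'$. The countably many conjugate neighborhoods contain a common neighborhood, which contradicts Lemma~\ref{frame}.
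\end{proof}

\section{The power maps are open}\label{power}

\begin{proposition}\label{open}
If $\ell\ne\ch K$ is prime, then every element of $G_M$ is the $\ell$th power of an element of $G_M$.
\end{proposition}

Fix a model $M_0$, and let $H=\{y^\ell:y\in G_{M_0}\}$. It suffices to show that $H$ is open in $K^\times$. Indeed, since $M_0$ is arbitrary, the $\ell$th power map is then open at $1$, and the proposition follows by saturation.

The group $H$ is relatively definable in $G_{M_0}$. This is clear if $\tau$ is indiscrete. Otherwise, take an $M_0$-definable neighborhood $N$ such that $1+y+\cdots+y^{\ell-1}\in R_{M_0}^\times$ for $y\in1+N$. For such $y$, the condition $y^\ell\in G_{M_0}$ implies $y\in G_{M_0}$. So $H=G_{M_0}\cap\{y^\ell:y\in1+N\}$.

Fix a neighborhood $N_0\subseteq I_{M_0}$. Then each coset of $H$ has definable intersection with $1+N_0$. Let $H_0=H\cap(1+N_0)$. For the rest of this section, models contain $M_0$ and define $N_0$.

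\subsection{Finite index}

\begin{lemma}\label{recur}
If $(c_e)$ is an $M$-indiscernible box in $K$, then there is $\epsilon\ne0$ with $1+\epsilon c_e\in H\cap G_M$ for all $e$.
\end{lemma}
\begin{proof}
We may assume $c_e\ne0$. Let $N\subseteq N_0$ be an $M$-definable neighborhood, and put $U=\{u\in N\setminus\{0\}:1+u\in H\}$. By compactness, it is enough to show that $\bigcap_ec_e^{-1}U\ne\emptyset$. By Fact~\ref{box}, it is enough to show that there is no row $(a_jU)_j$ with $a_j\ne0$.

Choose a neighborhood $N_1\subseteq N_0$ such that $Y=(1+N_1)\setminus\{0\}$ satisfies $(y/y')^\ell\in1+N$ for $y,y'\in Y$. The set $Y$ is rich. Applying Lemma~\ref{nest} to $(z,y)\mapsto zy^\ell$, we see that each infinite definable $Z\subseteq K^\times$ has an infinite definable subset in which the ratio of any two distinct elements lies in $1+U$.

Fix $d$. Call $u\in K^d$ \emph{good} if every $u_i$ is non-zero and $\bigcap_iu_iU\ne\emptyset$. Each line $\{(u_1+s,\ldots,u_d+s):s\in K\}$ has only finitely many points that are not good. Otherwise, $d$ applications of the previous paragraph would give two such parameters $s\neq s'$ with $(u_i+s')/(u_i+s)\in1+U$ for all $i$. Then $s'-s\in\bigcap_i(u_i+s)U$, a contradiction. By saturation, the number of these points is bounded by some $m$ independent of the line.

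Suppose $(a_jU)_j$ is a row, and fix a length $L$. For $e\in\{1,\ldots,L\}^d$, let $v_e=(a_{e_1}^{-1},\ldots,a_{e_d}^{-1})$. Put $g=\sum_es_ev_e$, where the $s_e$ are chosen independently and uniformly from a finite subset of $K$ of size greater than $mL^d$. When only $s_e$ varies, the tuple $(g_ia_{e_i})_i$ moves along a line of the above kind. So with positive probability all $L^d$ of these tuples are good. The rows $(g_ia_jU)_{j\le L}$ then form a pattern of depth $d$. As $d$ and $L$ are arbitrary, this contradicts NTP$_2$.
\end{proof}

\begin{lemma}\label{index}
For some $M$, and hence for all larger $M$, the index of $H\cap G_M$ in $G_M$ is finite.
\end{lemma}
\begin{proof}
Suppose not. Applying Lemma~\ref{recur} to an indiscernible frame, we get a frame $(h_e)$ in $H_0\cap(1+B)$. Let $M$ define its margin. Choose $b_j\in G_M$, for $j<\omega$, in distinct cosets of $H$. For each type $\lambda$ of $\emptyset$-indiscernible box in $K$, and each $i<\omega$, take a box $T_{\lambda,i}$ of that type.

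By extraction, we may assume that $(h_e)$, $(b_j)$ and all the $T_{\lambda,i}$ are mutually indiscernible over $M$. This preserves the stated properties, since $H\cap G_M=H_0\cap G_M$. Let $x_{j,e}=b_jh_e$, so that $x_{j,e}\in h_e+I_M$. The definable sets $X_j=b_jH_0H_0$ are pairwise disjoint. Let $t_{\lambda,i}$ be the first entry of $T_{\lambda,i}$.

Consider finitely many of the boxes $T_{\lambda,i}$, and let $t$ range over the sums with one entry from each. The elements $t/x_{j,e}$ form an $M$-indiscernible box. By Lemma~\ref{recur} there is $\epsilon\neq0$ such that always
\[ \epsilon t\in I_M\qquad\text{and}\qquad x_{j,e}+\epsilon t\in X_j. \]
Let $\eta=\epsilon\sum t_{\lambda,i}$, summed over the chosen boxes. Then $x_{j,e}+\eta+\sum\epsilon(T_{\lambda,i}-t_{\lambda,i})\subseteq X_j$.

By compactness, there are $\epsilon\ne0$ and $\eta\in I_M$ such that the sets
\[ E_i=\bigcup_\lambda\epsilon(T_{\lambda,i}-t_{\lambda,i}) \]
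lie in $I_M$ and satisfy $x_{j,e}+\eta+D_0\subseteq X_j$ for all $j,e$. Each $E_i$ is small, rich and contains $0$. This contradicts Proposition~\ref{key}.
\end{proof}

\subsection{Index one}

Call a definable set $X$ \emph{$H$-open} if for each $x\in X$ there are a neighborhood $N$ and $c_1,\ldots,c_s\in K^\times$ with
\[ x+\Big(N\cap\bigcap_ic_i(H-1)\Big)\subseteq X. \]
Definable $\tau$-open sets are $H$-open, and so are their intersections with cosets of $H$, when definable. The class is closed under finite intersections, affine maps and automorphisms over $M_0$.

\begin{lemma}\label{Hopen}
Let $(z_e)$ be a frame with an $M$-definable margin. There is no row of $H$-open sets each of which meets $z_e+I_M$ for every $e$.
\end{lemma}
\begin{proof}
We first show that $N\cap(H-1)$ absorbs any finite set $S\ni0$, for each neighborhood $N$. Take $M'$ as in Lemma~\ref{index}, with $I_{M'}\subseteq N$. Let $k'$ be the field $k(S)$, and choose $\epsilon\neq0$ with $1+k'\epsilon\subseteq G_{M'}$. The cosets of $H$ give a finite coloring of this line by definable sets. By Lemma~\ref{color} there is $m\in k'$ such that $1+(m+S)\epsilon$ lies in one coset. For $\delta=\epsilon/(1+m\epsilon)$ we get $1+\delta S\subseteq H\cap G_{M'}$, as required.

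Now suppose $(X_j)$ is a row of $H$-open sets, with $p_{j,e}\in X_j\cap(z_e+I_M)$. By the first paragraph and saturation, a dilate $V$ of a small rich additive group satisfies $V\subseteq I_M$ and $p_{j,e}+V\subseteq X_j$ for all $j,e$. Proposition~\ref{key}, with $E_i=V$, gives a contradiction.
\end{proof}

Say that a definable set is \emph{$M$-dense} if it meets $m+I_M$ for every $m\in M$.

\begin{lemma}\label{meet}
If $V_1,\ldots,V_s$ are $H$-open and $M$-dense, then there is $b$ such that all the sets $V_i\cap(V_j-b)$ are $M$-dense.
\end{lemma}
\begin{proof}
Write $I=I_M$. For $V,V'\in\{V_1,\ldots,V_s\}$, $m\in M$, and an $M$-definable open neighborhood $N$, put
\[ Z=V'-\big(V\cap(m+N)\big). \]
By saturation, it suffices to show that any finitely many such sets have a common point $b$. We claim that for each $Z$ there is a finite $F\subseteq I$ with $I\subseteq F+Z$. Granting this, apply Corollary~\ref{synd}(2) to the $k$-span of the finitely many sets $F$.

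To prove the claim, take an $M$-definable neighborhood $N_1$ with $N_1+N_1\subseteq N$. Dilating a frame in $M\cap B$, we get a frame in $M\cap N_1$ with $M$-definable margin. Extract from it a frame $T=(t_e)$ that is indiscernible over $M$ and the parameters of $V$ and $V'$. Translation by elements of $M$ preserves $M$-density, so each $V-t_e$ and $V'-t_e$ is $M$-dense. Also $T\subseteq N_1$.

Let $N_2$ be an $M$-definable open neighborhood. The set $(V-t_e)\cap(m+N_2)$ is $H$-open and meets $m'+I$ for all $m'\in M\cap(m+N_2)$. The same holds for its $M$-conjugates. Since $M\cap(m+N_2)$ contains a frame with $M$-definable margin, Lemma~\ref{Hopen} shows that this set does not divide over $M$. By Fact~\ref{box} and saturation, there is $\eta\in m+I$ with $\eta+T\subseteq V$. Similarly there is $\eta'\in m+I$ with $\eta'+T\subseteq V'$.

The set
\[ W=\big((V\cap(m+N))-\eta\big)\cap(V'-\eta') \]
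is $H$-open and contains $T$. By Lemma~\ref{Hopen} applied to $T$, only finitely many translates $W+b$ with $b\in I$ can be pairwise disjoint. So $I\subseteq F_0+(W-W)$ for a finite $F_0\subseteq I$. As $W-W\subseteq Z+(\eta-\eta')$ and $\eta-\eta'\in I$, the claim follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{open}]
Take $G_M$ as in Lemma~\ref{index}, and let $H_1$ be the closure of $H\cap G_M$ in $G_M$. It is a closed subgroup of finite index in an open group, so it is open. If $H_1\subseteq H$, we are done.

Otherwise take $b\in H_1\setminus H$. Both $H$ and $bH$ are dense in $H_1$. Choose an open neighborhood $N\subseteq N_0$ with $(1+N)\setminus\{0\}\subseteq H_1$. The sets $H\cap(1+N)$ and $bH\cap(1+N)$ are disjoint, $H$-open, and dense in $1+N$. Enlarge $M$ to define $N$, and take $\delta\in I_M\setminus\{0\}$. Their images $X_0,X_1$ under $x\mapsto(x-1)/\delta$ are $M$-dense.

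Applying Lemma~\ref{meet} repeatedly, we find $b_1,b_2,\ldots$ for which all the sets $X_\pi$ are $H$-open and $M$-dense. This contradicts Remark~\ref{cube}.
\end{proof}

\section{V-topological coarsenings}\label{val}

\subsection{Valuation overrings}

Assume in this subsection that $\tau$ is Hausdorff, and fix $M$. Let $\mathcal{V}$ be the set of valuation rings $\Oo\ne K$ of $K$ that contain $R_M$. They need not be definable. By Chevalley's theorem, $\mathcal{V}\ne\emptyset$. Let $\sigma$ be the topology they generate. Its basic neighborhoods of $0$ are the finite intersections of dilates of rings in $\mathcal{V}$, and these are $R_M$-modules.

\begin{lemma}\label{baire}
The $\sigma$-closure of $B$ is a $\sigma$-neighborhood of $0$.
\end{lemma}
\begin{proof}
Otherwise, no $\tau$-bounded set is $\sigma$-dense in a $\sigma$-neighborhood of $0$. Fix $r$ and distinct $b_1,\ldots,b_L\in B$. Starting with $Q_{r+1}=K$, we choose $c_i$, $t_i$ and a basic $\sigma$-neighborhood $Q_i$ for $i=r,r-1,\ldots,1$ in turn.

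Choose $c_i$ so that $c_iB$ contains all sums $\sum_{h>i}t_hb_{e_h}$. Choose $t_i\in Q_{i+1}$ outside the $\sigma$-closure of the $\tau$-bounded set $\bigcup_{j\ne j'}c_i(B-B)/(b_j-b_{j'})$. Then choose $Q_i\subseteq Q_{i+1}$ with
\[ t_i(b_j-b_{j'})\notin c_i(B-B)+Q_i\qquad(j\ne j'). \]
For $h<i$ we have $t_hB\subseteq Q_{h+1}\subseteq Q_i$. So for each $i$, the sets
\[ X_{i,j}=t_ib_j+c_iB+\sum_{h<i}t_hB\qquad(1\le j\le L) \]
are pairwise disjoint. The point $\sum_ht_hb_{e_h}$ lies in every $X_{i,e_i}$. The form of the $i$th row depends on neither $r$ nor $L$, which contradicts strongness.
\end{proof}

Each $\Oo\in\mathcal{V}$ is $\sigma$-closed, so it contains the $\sigma$-closure of $B$. It follows that $\sigma$ is generated by finitely many rings $\Oo_1,\ldots,\Oo_s\in\mathcal{V}$, which we take pairwise independent. Let $\mm_i$ be the maximal ideal of $\Oo_i$. Choose $c\ne0$ so that
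\[ Q=c(\Oo_1\cap\cdots\cap\Oo_s) \]
lies in the $\sigma$-closure of $B$. Then $Q\subseteq\Oo$ for every $\Oo\in\mathcal{V}$. By the approximation theorem, each $\Oo\in\mathcal{V}$ induces the same topology as some $\Oo_i$.

\begin{lemma}\label{newton}
Let $M'\supseteq M$ be a model, $\epsilon\in I_{M'}$, and $w\in R_{M'}\cap\epsilon Q$. For each prime $\ell\ne\ch K$, there is $u\in1+wR_{M'}$ with $(1+w)u^\ell\in G_{M'}$.
\end{lemma}
\begin{proof}
Let $\mathfrak{p}\supseteq I_{M'}$ be a prime of $R_{M'}$. A valuation ring dominating the localization at $\mathfrak{p}$ belongs to $\mathcal{V}$, so its maximal ideal contains $\epsilon Q$. Hence $w\in\mathfrak{p}$. Thus $w$ is nilpotent modulo $I_{M'}$. Now iterate the relation $(1+w)(1-w/\ell)^\ell\in1+w^2R_{M'}$.
\end{proof}

\begin{proposition}\label{one}
All the rings in $\mathcal{V}$ induce the same topology. Moreover, for each prime $\ell\ne\ch K$, there is a non-trivial valuation on $K$ of residue characteristic $\ch K$ whose maximal ideal $\mm$ satisfies $1+\mm\subseteq(K^\times)^\ell$.
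\end{proposition}
\begin{proof}
Suppose $s\ge2$. Let $\ell=2$ if $\ch K\neq2$, and $\ell=3$ otherwise. Then $K$ contains a primitive $\ell$th root of unity $\zeta$; in characteristic $2$ this holds because $K$ is Artin--Schreier closed \cite{Hempel}. Put $\zeta_1=1$ and $\zeta_i=\zeta$ for $i\ge2$.

By approximation, take $y_1$ with $y_1-\zeta_i\in c\Oo_i$ for all $i$. Let $M'\supseteq M$ contain $y_1$, $c$, and a non-zero element of $\bigcap_i\mm_i$. Then both $I_{M'}$ and $QI_{M'}$ lie in $\bigcap_i\mm_i$. Fix a non-zero $\epsilon\in I_{M'}$.

The set $y_1+Q$ contains elements arbitrarily close to $\zeta_i$ in the topology of $\Oo_i$, for all $i$ at once. Since $B$ is $\sigma$-dense in $Q$, so does $y_1+B$. Hence there is $y\in R_{M'}$ with
\[ y-\zeta_i\in\mm_i\ \text{ for all }i,\qquad w:=y^\ell-1\in\epsilon Q. \]
Take $u$ as in Lemma~\ref{newton}. Then $u\in1+\bigcap_i\mm_i$ and $(yu)^\ell\in G_{M'}$. By Proposition~\ref{open}, $yu\in\zeta^jG_{M'}$ for some $j$. Reducing modulo $\mm_1$ gives $\zeta^j=1$, while reducing modulo $\mm_2$ gives $\zeta^j=\zeta$. So $s=1$.

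Now let $\ell\ne\ch K$ be arbitrary, and fix a non-zero $\epsilon_0\in I_M$. We claim that $1+x$ is an $\ell$th power for each $x\in\epsilon_0Q$. Take $M'\supseteq M$ containing $x$, and a non-zero $\epsilon\in I_{M'}$. By density there is $x_0\in\epsilon_0B\subseteq I_M$ with $x-x_0\in\epsilon Q$. By Lemma~\ref{field},
\[ w=\frac{x-x_0}{1+x_0}\in R_{M'}\cap\epsilon Q. \]
Lemma~\ref{newton} and Proposition~\ref{open} show that $1+w$ and $1+x_0$ are $\ell$th powers. Their product is $1+x$, which proves the claim.

Finally, take a model $M''\supseteq M$ containing $\epsilon_0c$, and $\Oo'\in\mathcal{V}$ containing $R_{M''}$. Since $s=1$, the join $\Oo_1\Oo'$ is a non-trivial valuation ring. It contains the field $M''$, so $\epsilon_0c$ is a unit in it. Its maximal ideal therefore lies in $\epsilon_0c\Oo_1=\epsilon_0Q$.
\end{proof}

\subsection{Proofs of the main theorems}\label{proofs}

\begin{proof}[Proof of Theorem~\ref{vtop}]
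We may work in a monster model. Let $\tau'$ be a definable V-topology. Its definable neighborhoods of $0$ absorb small sets, so they are rich. Each contains $\Sigma_\nu(Y-Y)$ for a smaller one $Y$. Thus $\tau'$ is coarser than $\tau$, and $\tau$ is Hausdorff.

If $M$ defines a bounded $\tau'$-neighborhood $B'$ of $0$, then $\bigcup_{c\in M^\times}cB'$ is a valuation ring inducing $\tau'$ (see \cite{PZ} or \cite[\S2]{VI}). It contains $R_M$. Given two definable V-topologies, choose one $M$ for both and apply Proposition~\ref{one}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{hens}]
We follow Johnson's reduction. Suppose $\Oo$ has distinct extensions $\Oo_1,\Oo_2$ to a finite normal extension $L$.

These extensions are definable. Indeed, the integral closure $\widetilde{\Oo}$ of $\Oo$ in $L$ is definable by means of minimal polynomials. It is semilocal, and each of its maximal ideals has the form $\{x:ax\in\operatorname{Jac}(\widetilde{\Oo})\}$ for some $a$. The extensions of $\Oo$ are the localizations at these ideals.

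The rings $\Oo_1$ and $\Oo_2$ are incomparable, and their join is the definable set of products $\Oo_1\cdot\Oo_2$. On the residue field of the join, they induce two independent non-trivial definable valuations. This field is interpretable, so Theorem~\ref{vtop} is contradicted.
\end{proof}

\begin{fact}[\cite{JK}]\label{canon}
Let $\ell$ be prime. Let $L$ be a field that contains $\sqrt{-1}$, has a cyclic extension of degree $\ell$, and contains a primitive $\ell$th root of unity if $\ell\ne\ch L$. Then the canonical $\ell$-henselian valuation of $L$ is $\emptyset$-definable in the language of rings.
\end{fact}

This valuation is non-trivial if $L$ has any non-trivial $\ell$-henselian valuation. It refines each $\ell$-henselian valuation whose residue field has a cyclic extension of degree $\ell$. Recall also that, when $L$ contains the $\ell$th roots of unity, a valuation of residue characteristic different from $\ell$ is $\ell$-henselian if and only if $1+\mm\subseteq(L^\times)^\ell$; see \cite[\S4.2]{EP}.

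\begin{proof}[Proof of Theorem~\ref{shelah}]
By Theorem~\ref{hens}, it is enough to find a non-trivial valuation definable in the language of rings. For this we may assume that $K$ is a monster model.

The field $K$ is perfect: if $t\notin K^p$ in characteristic $p$, then $(x,y)\mapsto x^p+ty^p$ contradicts Lemma~\ref{nest}. By the Artin--Schreier theorem, $K(\sqrt{-1})$ is not algebraically closed. So some finite extension $L$ of $K(\sqrt{-1})$ has a cyclic extension of prime degree $\ell$. By \cite{Hempel}, $\ell\ne\ch K$. We may adjoin the $\ell$th roots of unity to $L$, since this has degree prime to $\ell$. Then $(L^\times)^\ell\ne L^\times$.

Apply our results to $L$. By Proposition~\ref{open}, its topology is not indiscrete. By Proposition~\ref{one}, $L$ has a non-trivial $\ell$-henselian valuation. Fact~\ref{canon} gives a non-trivial definable valuation on $L$, and its restriction to $K$ is non-trivial and definable.
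\end{proof}

\begin{proof}[Proof of Theorem~\ref{class}]
Dp-finite structures are strong and NIP. Conversely, let $K$ be a strong $n$-dependent field, and let $v$ be its canonical henselian valuation. We claim that the residue field $Kv$ is finite, real closed or separably closed.

Suppose not. Then $v$ is the finest henselian valuation on $K$ \cite[\S4.4]{EP}, so $Kv$ has no non-trivial henselian valuation. The residue field of $K(\sqrt{-1})$ is not separably closed. Hence there are a finite extension $L/K$ and a prime $\ell$ as in Fact~\ref{canon} such that the residue field of $L$ also has a cyclic extension of degree $\ell$. The canonical $\ell$-henselian valuation of $L$ restricts to a definable refinement of $v$. This refinement is henselian by Theorem~\ref{hens}, so it equals $v$. Thus $Kv$ is interpretable, and it contradicts Theorem~\ref{shelah}.

So $Kv$ is NIP. Boissonneau \cite[Theorem~3.9]{Boi} showed that a henselian valuation on an $n$-dependent field satisfies the algebraic conditions of the Anscombe--Jahnke theorem \cite{AJ}. That theorem then says that $(K,v)$ is NIP, because $Kv$ is. Being strong and NIP, $K$ is strongly dependent. Finally, the Shelah conjecture for strongly dependent fields, which is the case $n=1$ of Theorem~\ref{shelah}, implies that all such fields are dp-finite \cite[Proposition~3.9]{HHJ}.
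\end{proof}

\section{Remaining questions}\label{questions}

\begin{enumerate}
\item Theorem~\ref{class} shows that a strong pure field is either dp-finite or fails to be $n$-dependent for every $n$. Does each infinite field of the second kind satisfy a local-global principle for rational points, with respect to finitely many definable V-topologies, as in \cite{MR}? A positive answer would include the conjecture that infinite supersimple fields are PAC. Our methods do not reach this.
\item If $K$ is strong and $n$-dependent, possibly with extra structure, and $\tau$ is Hausdorff, must $\tau$ have finite weight in the sense of \cite{VI}?
\end{enumerate}

\end{document}
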